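\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\lG}{{}^LG}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
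\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}^{ss}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}

\title{A local proof of the non-emptiness of supercuspidal $L$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an unramified semisimple group over a local field whose characteristic is positive and prime to the order of the Weyl group. Beuzart-Plessis, Harris and Thorne showed that every irreducible $L$-parameter of $G$ belongs to a generic supercuspidal representation, provided that certain trace formulas over function fields can be stabilized. We give a short local proof, which needs no such hypothesis.
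\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} Let $F$ be a local field of characteristic $p>0$, and let $G$ be a reductive group over $F$. Genestier--Lafforgue \cite{GL} and Fargues--Scholze \cite{FS} attach a semisimple parameter
\[ \cL(\pi):W_F\to \lG(\mathbb{C}) \]
to each irreducible smooth representation $\pi$ of $G(F)$. The two constructions agree \cite{LH23} and do not depend on the auxiliary prime $\ell$ \cite{Sc25}. Neither of them tells us which parameters occur. The essential case is that of an irreducible parameter; for semisimple $G$, this means a semisimple parameter with finite centralizer in $\hG$.

Beuzart-Plessis, Harris and Thorne \cite{BHT} treated this case conditionally, following a plan from \cite{BHKT}. They globalize the parameter, prove a potential automorphy theorem, apply the multiplicity one theorem of Gaitsgory--Raskin \cite{GR25}, and then descend by comparing trace formulas, whose stabilization they assume. Cotner and Feng \cite{CFa,CFb} have since computed $\cL$ on inertia for Yu's supercuspidal representations. When $p$ is prime to the order of the Weyl group, this shows that the restriction to inertia of an irreducible parameter always occurs. They also determine the image of Frobenius when the associated torus is maximally unramified, and for forms of $\mathrm{SL}_n$ that split over an unramified extension.

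\textbf{Results of this paper.} We prove \cite[Theorem 1.1]{BHT} without its hypothesis on trace formulas.

\begin{theorem}[Theorem \ref{thm_main}]\label{thm_intro}
Let $F$ be a local field of characteristic $p>0$, and let $G$ be an unramified semisimple group over $F$ whose absolute Weyl group has order prime to $p$. Then every irreducible parameter $\tau:W_F\to\lG(\mathbb{C})$ is equal to $\cL(\pi)$ for some irreducible generic supercuspidal representation $\pi$ of $G(F)$.
\end{theorem}

\textbf{Methods.} We keep two ideas from \cite{BHT}: one should descend a multiplicity one statement through a soluble tower of fields, and one should measure multiplicities with the types of Rodier \cite{Rod}. Our tower, however, consists of local fields. We use no automorphic forms, no case of the geometric Langlands conjecture, and no construction or classification of supercuspidal representations. There is also no wild descent.

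Suppose first that $\tau$ is sufficiently regular. It then determines a torus $S$, and there is a tame extension $E/F$ over which $\tau$ becomes the parameter of a principal series. For $F\subset K\subset E$, the parameters near $\tau|_{W_K}$ are indexed by the characters of a quotient $A_K$ of $S(K)$. The group ring of $A_K$ therefore maps to a direct factor of the Hecke algebra of Rodier's type in $G(K)$. We show that this map is an isomorphism, by combining three facts.
\begin{enumerate}
\item It is an isomorphism for $E$ in characteristic $0$. The point is that no supercuspidal representation has a regular principal series parameter.
\item If $L/K$ is cyclic of prime degree $\ell$ and the map is an $\ell$-integral isomorphism for $L$, then the same holds for $K$. Indeed, modulo $\ell$, both rings for $K$ are the Tate cohomology of the rings for $L$.
\item If $\ell\nmid[E:K]$ and $\mu_\ell\subset K$, then an isomorphism in characteristic $0$ is $\ell$-integral. Here all congruences come from twisting on a Levi subgroup.
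\end{enumerate}
If one descends through the primes in decreasing order, then (3) supplies exactly the hypothesis of (2). A general irreducible parameter becomes congruent to a regular one over an unramified extension of large prime degree $m$, and a count modulo $m$ completes the proof.

Several of the tools have a history. Functoriality by Tate cohomology is due to Treumann--Venkatesh \cite{TV}, and its compatibility with excursion operators to Feng \cite{Fe24,Fe23}. Proposition \ref{prop_bc} is a variant of Feng's theorems, stated for operators rather than eigenvalues. We prove it directly with Steenrod's power operation, which Lonergan \cite{Lo} used on affine Grassmannians. For $\GL_n$, Dhar--Nadimpalli \cite{DN} studied the Tate cohomology of Whittaker models in families. Cotner--Feng \cite{CFb} introduced the use of \cite{Sc25} to combine such congruences at different primes, and of large unramified extensions to create torsion. For (1) we use the Chern class of the determinant bundle, whose action on Satake sheaves goes back to Ginzburg \cite{Gi}; related commutators between different legs appear in \cite{LW}.

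\textbf{Structure of this paper.} In \S\ref{sec_review} we list the known facts that we use and define regular parameters. The types are defined in \S\ref{sec_types}. The two geometric arguments, behind (2) and (1) respectively, are in \S\ref{sec_bc} and \S\ref{sec_mult}. The descent is carried out in \S\ref{sec_descent}.

\subsection{Notation}
We write $F=\Fq((t))$. For a finite separable extension $K/F$, we write $\cO_K\supset\fm_K$ for its valuation ring and maximal ideal, and $W_K\supset I_K\supset P_K$ for its Weil, inertia and wild inertia groups. Representations and parameters have coefficients in $\Qb\subset\mathbb{C}$ unless we say otherwise. For a prime $\ell\neq p$ we fix an embedding $\Qb\subset\Qb_\ell$. We then write $\cO$ for the ring of integers of a sufficiently large finite extension of $\mathbb{Q}_\ell$, with uniformizer $\varpi$ and residue field $k$. Parabolic induction is normalized.

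Until \S\ref{ssec_main}, $G$ is a connected reductive group over $\Fq$ \emph{whose centre is a torus}, and whose absolute Weyl group $W$ has order prime to $p$. We fix a pinning over $\Fq$, with opposite Borel subgroups $B=TU$ and $\overline{B}$. We take $\lG=\hG\rtimes\langle\vartheta\rangle$, where $\vartheta$ is the pinned automorphism given by Frobenius.

\section{Review of Galois parameters}\label{sec_review}

Let $\Par_K$ be the stack of $L$-parameters of $G$ over $K$, and let $\cZ_K(\Lambda)$ be its ring of functions over a coefficient ring $\Lambda$. A representation $V$ of $(\lG)^I$, for a finite set $I$, defines a $W_K^I$-equivariant vector bundle $\cV$ on $\Par_K$. It also defines a Satake sheaf $\cS_V$ on the local Hecke stack over $(\Div^1_K)^I$. This sheaf is the kernel of the Hecke operator $T_V$.

\begin{theorem}\label{thm_known}
Let $\ell\neq p$ be a prime, and let $\Lambda$ be $\cO$, $k$ or $\Qb_\ell$.
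\begin{enumerate}
\item Perfect complexes on $\Par_K$ act on the compact objects of $D(\Bun_G,\Lambda)$, with $\cV$ acting by $T_V$. In particular $\cZ_K(\Lambda)$ maps to the Bernstein centre of $G(K)$ over $\Lambda$, compatibly with change of $\Lambda$. A function $z$ acts on an irreducible $\Qb_\ell$-representation $\pi$ by $z(\cL(\pi))$.
\item This map is compatible with class field theory for tori, twisting, central characters, parabolic induction, Weil restriction, and homomorphisms that induce an isomorphism of adjoint groups.
\item The maps for $\Lambda=\Qb_\ell$, as $\ell$ varies, come from a single map defined over $\mathbb{Q}(\sqrt q)$.
\item If $J\subset G(K)$ is an open pro-$p$ subgroup, then $\cO[J\backslash G(K)/J]$ is a finite $\cZ_K(\cO)$-module.
\item Let $P_K\subset Q\subset I_K$ be a closed subgroup of pro-order prime to $\ell$, let $\tau$ be a parameter over $\cO$, and let $H\subset\hG$ be the centralizer of $\tau(Q)$. Then $H^\circ$ is reductive over $\cO$, the quotient $H/H^\circ$ is finite \'etale, and $c\mapsto c\tau$ identifies $Z^1(W_K/Q,H)/H$ with an open and closed substack of $\Par_K$ over $\cO$.
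\item Let $V$ be a representation of $\lG$ over $k$ which is tilting for $\hG$. On any finite union of connected components of $\Par_K$, every endomorphism of $\cV$ has the form $\varphi\mapsto\tilde u(\varphi(w_1),\dots,\varphi(w_r))$, for some $w_i\in W_K$ and some $\hG$-equivariant morphism $\tilde u:(\lG)^r\to\End V$.
\end{enumerate}
\end{theorem}

For (1) and (2), see \cite[Theorem X.0.1, \S\S IX.5--IX.7]{FS}. The condition on $\ell$ imposed there is empty for us, since $\pi_1(\hG)$ is torsion-free. Part (3) is \cite[Theorem 1.1, Remark 1.3]{Sc25}. Part (4) is the form in which \cite[Theorem 1.2]{DHKM24} is proved in \S3 of that paper, and (5) follows from \cite[Appendix A]{DHKM25}. Part (6) results from applying $R\Gamma(\hG,\End V\otimes-)$ to the sifted colimit in \cite[Theorem VIII.3.6]{FS}: each $\End V\otimes k[\hG^r]$ has a good filtration, and hence no higher cohomology.

We call a positive integer \emph{small} if all its prime factors are less than $p$. The primes dividing the order of an irreducible Weyl group form an initial segment of the primes, so $|W|$ is small. From now on, $Q$ denotes the kernel of $I_F\to\prod_{\ell<p}\mathbb{Z}_\ell(1)$. We say that a parameter $\tau:W_F\to\lG$ is \emph{$Q$-regular} if it has finite image and the centralizer of $\tau(Q)$ in $\hG$ is $\hT$. In that case $\tau(Q)\subset\hT$, and $\tau(W_F)$ normalizes $\hT$.

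\begin{lemma}\label{lem_E}
Let $\tau$ be $Q$-regular. There is a Galois extension $E/F$ of small degree, containing $\mu_\ell$ for all primes $\ell<p$, such that $\tau(W_E)\subset{}^LT$ after conjugating $\tau$ by an element of $N_{\hG}(\hT)$.
\end{lemma}

\begin{proof}
Consider the image of $W_F$ in $W\rtimes\langle\vartheta\rangle$. The image of inertia is cyclic of small order, so its automorphism group also has small order. Write the image of a Frobenius element as a product $\phi_1\phi_2$ of two of its powers, where $\phi_1$ has small order and the order of $\phi_2$ has no prime factor less than $p$. Then $\phi_2$ is central in the image. By the Schur--Zassenhaus theorem, it is $W$-conjugate to an element of $\langle\vartheta\rangle$. We obtain $E$ by adjoining the roots of unity to the fixed field of $\phi_2$; the degree stays small, since $[F(\mu_\ell):F]$ divides $\ell-1$.
\end{proof}

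Given such $\tau$ and $E$, let $S$ be the $F$-torus whose dual $\hS$ is $\hT$, with $W_F$ acting through $\tau$. For $F\subset K\subset E$, let $S(K)^+$ be the largest compact subgroup of $S(K)$ whose pro-order has no prime factor less than $p$, and set
\[ A_K=S(K)/S(K)^+. \]
This is a finitely generated abelian group. If $L/K$ is a Galois subextension of $E/F$, then $A_K=A_L^{\Gal(L/K)}$, because $[L:K]$ is small.

Under the Langlands correspondence for $S$, the characters of $A_K$ correspond to the classes in $H^1(W_K/Q,\hS)$. Indeed, $S$ splits over an unramified extension $E'$ of $E$, the norm $S(E')^+\to S(K)^+$ is surjective, and over $E'$ the assertion is class field theory. Thus $A_K$ is the group of those characters of the diagonalizable group $Z^1(W_K/Q,\hS)$ that are trivial on coboundaries. By Theorem \ref{thm_known}(5), the family $c\mapsto c\tau|_{W_K}$ is cut out by an idempotent $e_K\in\cZ_K(\Lambda)$, and
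\begin{equation}\label{eq_ring}
e_K\cZ_K(\Lambda)=\Lambda[A_K].
\end{equation}
Here $\Lambda$ may be $\Qb$, or $\cO$ or $k$ for any prime $\ell<p$. We write $[a]\in\cZ_K(\Lambda)$ for the function corresponding to $a\in A_K$.

\section{Construction of types}\label{sec_types}

Let $\xi:U\to\mathbb{G}_a$ be the sum of the simple root coordinates; it is defined over $\Fq$. Let $h$ be the largest height of a root, and fix a positive integer $n\geq 2h$. Choose a character $\psi:F\to\mu_p$ that is trivial on $t^{2n}\fm_F$ but not on $t^{2n}\cO_F$. If $K/F$ is tame, then $\psi_K=\psi\circ\operatorname{Tr}_{K/F}$ is trivial on $t^{2n}\fm_K$ but not on $t^{2n}\cO_K$.

For an ideal $\mathfrak{a}\subset\fm_K$, we write $G(\mathfrak{a})$, $U(\mathfrak{a})$ and $\overline{B}(\mathfrak{a})$ for the principal congruence subgroups. Define
\[ J_K=\overline{B}(t^n\fm_K)\,U(t^n\cO_K),\qquad \chi_K(bu)=\psi_K(\xi(u)). \]
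The two factors commute modulo $G(t^{2n}\fm_K)$. Hence $J_K$ is a pro-$p$ group and $\chi_K$ is a character of it. We give $J_K$ volume $1$, write $\epsilon_K$ for the idempotent attached to $\chi_K$, and set
\[ \cH_K(\Lambda)=\epsilon_K\,C_c^\infty(G(K),\Lambda)\,\epsilon_K. \]
The next proposition is essentially due to Rodier \cite{Rod}; compare \cite[\S4]{BHT}.

\begin{proposition}\label{prop_rodier}
For every smooth representation $\pi$ of $G(K)$, the map from $\epsilon_K\pi$ to the $(U(K),\psi_K\circ\xi)$-coinvariants of $\pi$ is injective.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq_intertwine}
\epsilon_K\,u\,\epsilon_K=0\qquad\text{for }u\in U(\fm_K)\smallsetminus U(t^n\cO_K).
\end{equation}
Let $e$ be the ramification index of $K/F$. Then $u\in U(\fm_K^i)$ for some $1\leq i<ne$, with non-zero leading term $Y\in\mathfrak{u}$. Extend $d\xi$ to $\mathfrak{g}$ by zero on $\overline{\mathfrak{b}}$. Since $p$ is very good, the derived Lie algebra has a non-degenerate invariant form. Under this form $d\xi$ corresponds to a regular nilpotent element $N\in\overline{\mathfrak{u}}$, and $[N,-]:\mathfrak{u}\to\mathfrak{b}$ is injective \cite[Lemma 3.1.2]{Ri}. So the linear form $d\xi([Y,-])$ is non-zero on $\overline{\mathfrak{b}}$. We can therefore find $b\in\overline{B}(\fm_K^{2ne-i})$ with $\chi_K(ubu^{-1}b^{-1})\neq1$. Both $b$ and $ubu^{-1}$ lie in $J_K$, and \eqref{eq_intertwine} follows.

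Let $s=(2\rho^\vee)(t)$. Conjugate by $s^{-i}$ the type defined by the integer $n+i$ and the character $\psi(t^{-2i}\,\cdot\,)$. We obtain a group $\overline{B}_iU_i$ with the character $bu\mapsto\psi_K(\xi(u))$; let $\epsilon_i$ be its idempotent. The groups $\overline{B}_i$ decrease, and the groups $U_i$ increase and exhaust $U(K)$. Hence $\epsilon_{i+1}$ acts on $\epsilon_i\pi$ by averaging over $U_{i+1}$ against $\psi_K\circ\xi$. Since $n\geq2h$, we have $s^iU_{i+1}s^{-i}\subset U(\fm_K)$, and \eqref{eq_intertwine} for $n+i$ gives
\[ \epsilon_i\epsilon_{i+1}\epsilon_i=[U_{i+1}:U_i]^{-1}\epsilon_i. \]
So averaging over $U_i$ is injective on $\epsilon_0\pi$ for every $i$. This proves the proposition.
\end{proof}

Now let $L/K$ be a cyclic extension of prime degree $\ell\neq p$, with Galois group $\langle\sigma\rangle$. For a $\sigma$-invariant function $f\in C_c^\infty(G(L),k)$, define
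\[ \br(f)=(f|_{G(K)})^{1/\ell}\in C_c^\infty(G(K),k), \]
the root being taken pointwise. This is the Brauer map of \cite{TV}, up to Frobenius. For a $k[\sigma]$-module $M$, we write $\widehat{H}^0(M)=M^\sigma/(1+\sigma+\dots+\sigma^{\ell-1})M$.

\begin{lemma}\label{lem_brauer}
The map $\br$ induces a semilinear bijection $\widehat{H}^0(\cH_L(k))\to\cH_K(k)$, which sends $\epsilon_L$ to $\epsilon_K$.
\end{lemma}

\begin{proof}
The pair $(J_L,\chi_L)$ is $\sigma$-invariant, we have $J_L^\sigma=J_K$, and $\chi_L|_{J_K}=\chi_K^\ell$. The space $\cH_L(k)$ is a sum of lines, one for each double coset $J_LgJ_L$ such that $\chi_L={}^g\chi_L$ on $J_L\cap{}^gJ_L$. The double cosets that are not $\sigma$-stable contribute nothing to $\widehat{H}^0$. Since $J_L$ is pro-$p$, Glauberman's lemma on coprime actions shows that the fixed points in a $\sigma$-stable double coset form exactly one double coset $J_KgJ_K$. Finally, a $\sigma$-invariant character of a pro-$p$ group is trivial if it is trivial on the fixed points. So $g\in G(K)$ supports an element of $\cH_L(k)$ if and only if it supports an element of $\cH_K(k)$.
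\end{proof}

\section{Base change modulo $\ell$}\label{sec_bc}

We keep the extension $L/K$, and work with coefficients in $k$. Let $G'=\Res_{L/K}G$, so that $\hG'=\hG^{\ell}$, with $\sigma$ permuting the factors cyclically. The stack of parameters of $G'$ is $\Par_L$. If $\varphi'$ is a parameter of $G'$, then $\varphi'|_{W_L}$ is the tuple $(\varphi_j)$ of the $\ell$ conjugates of the corresponding point of $\Par_L$.

Let $V$ be a representation of $\lG$ which is tilting for $\hG$. Then $V'=V^{\boxtimes\ell}$ is a representation of $\lG'$, in which $W_K$ also permutes the factors. Given $\gamma\in W_K$ and an endomorphism $u$ of $\cV$ over $\Par_L$, define $z\in\cZ_K(k)$ and $z'\in\cZ_L(k)^\sigma$ by
\[ z(\varphi)=\tr\big(\varphi(\gamma)\circ u(\varphi|_{W_L})\mid V\big),\qquad
z'(\varphi')=\tr\big(\varphi'(\gamma)\circ\textstyle\bigotimes_ju(\varphi_j)\mid V'\big). \]

\begin{proposition}\label{prop_bc}
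We have $\br(z'f)=z\br(f)$ for every $f\in C_c^\infty(G(L),k)^\sigma$.
\end{proposition}

\begin{proof}
\emph{Step 1: excursions.} Only finitely many components of the stacks of parameters act non-trivially on $f$ and $\br(f)$. We may therefore assume that $u$ is given by a morphism $\tilde u$ and elements $w_1,\dots,w_r\in W_L$, as in Theorem \ref{thm_known}(6).

We use a construction of the kind found in \cite{LZ}. Let $(\lG)^{r+1}$ act by right translation on the morphisms $(\lG)^{r+1}\to V$ that are equivariant for left translation by the diagonal $\hG$. For $v\in V$, let $\alpha(v)$ be the morphism
\[ (g_0,\dots,g_r)\mapsto g_0\,\tilde u(g_0^{-1}g_1,\dots,g_0^{-1}g_r)\,v. \]
Let $V_1$ be the representation generated by $\alpha(V)$, and let $\beta:V_1\to V$ be evaluation at the identity. Then $\alpha$ and $\beta$ are $\hG$-equivariant, and $\tilde u(g_1,\dots,g_r)=\beta\circ(1,g_1,\dots,g_r)\circ\alpha$. With $w=(1,w_1,\dots,w_r)$, the function $z$ is thus the composite
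\begin{equation}\label{eq_exc}
k\to V\boxtimes V^*\xrightarrow{\alpha}V_1\boxtimes V^*\xrightarrow{(w,1)}V_1\boxtimes V^*\xrightarrow{\beta}V\boxtimes V^*\xrightarrow{(\gamma,1)}V\boxtimes V^*\xrightarrow{\ev}k.
\end{equation}
The function $z'$ is given by the same formula, with each representation and each $\hG$-map replaced by its $\ell$-th external tensor power.

\emph{Step 2: shtukas.} Choose a $\sigma$-stable open pro-$p$ subgroup $J'\subset G(L)$ with $f\in k[G(L)/J']$, and let $J=J'\cap G(K)$. Set $X=\Div^1_K$ and $\widetilde X=\Div^1_L$. These are the quotients of $\cD=\Spd\widehat{\overline{K}}$ by $W_K$ and $W_L$.

For a finite set $I$, let $\nu:Y\to X^I$ be the space of local shtukas with level $J$. It classifies modifications, at the legs, from the trivial $G$-bundle to a geometrically trivial bundle with $J$-level structure. For a representation $M$ of $(\lG)^I$, the complex $\nu_!\cS_M$ is the fibre of $T_M(k[G(K)/J])$ at the trivial bundle. It is bounded, and becomes constant on $\cD^I$ \cite[\S\S IX.2--IX.3]{FS}. Its cohomology in degree $0$ is therefore a $W_K^I$-module $H(M)$. The action of $z$ on $H(k)=k[G(K)/J]$ is obtained by applying $H$ to \eqref{eq_exc}.

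Define $\nu':Y'\to X^I$ in the same way for $G'$ and $J'$. The representation $M'=M^{\boxtimes\ell}$ of $(\hG'\rtimes W_L)^I$ gives a $\sigma$-equivariant sheaf $\cS_{M'}$ on the base change of $Y'$ to $\widetilde X^I$. Let $\widehat{H}(M')$ be the $W_L^I$-module given by the Tate hypercohomology of $\sigma$ on $\nu'_!\cS_{M'}$, in degree $0$. For $M=V\boxtimes V^*$ it is even a $W_K^2$-module.

The fixed locus of $\sigma$ in $Y'$ is $Y$. This is clear for modifications, and holds for level structures because $H^1(\langle\sigma\rangle,J')=1$. On the complement of $Y$ the action is free. The equivariant cohomology with compact supports of the complement is then that of its quotient, which vanishes in large degrees; so its Tate cohomology is zero. Hence $\widehat{H}(M')$ may be computed after restricting $\cS_{M'}$ to $Y$. This is Smith's localization theorem.

\emph{Step 3: the power operation.} Let $\widetilde X^I_\circ\subset\widetilde X^I$ be the open subset on which any two legs with the same image in $X$ are equal. Over it, the legs split the covering of Fargues--Fontaine curves defined by $L/K$ along the divisor of modification. The local Hecke stack of $G'$ is therefore the $\ell$-th fibre power of that of $G$, with $\cS_{M'}=\cS_M^{\boxtimes\ell}$. So $\cS_{M'}|_Y=\cS_M^{\otimes\ell}$, with $\sigma$ permuting the factors.

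A local section $c:k\to\nu_!\cS_M$ gives an equivariant map
\[ c^{\otimes\ell}:k\to(\nu_!\cS_M)^{\otimes\ell}\to\nu_!(\cS_M^{\otimes\ell}), \]
and hence a class in Tate cohomology. This class is additive in $c$, since the cross terms in a binomial expansion form a transfer. By localization we obtain a morphism between the sheaves on $\widetilde X^I_\circ$ defined by $H(M)$ and $\widehat{H}(M')$.

The preimage of $\widetilde X^I_\circ$ in $\cD^I$ is connected. (Induct on $|I|$: over a geometric point, $\cD$ is a limit of punctured discs, from each of which we remove a discrete set of classical points.) Our morphism is therefore a single $W_L^I$-equivariant map
\[ P:H(M)\to\widehat{H}(M'). \]
Since $\widetilde X^I_\circ$ contains the diagonal, $P$ is compatible with fusion and with $\hG$-maps. So $P$ commutes with all the arrows in \eqref{eq_exc}, except perhaps $(\gamma,1)$. For $M=k$, it is the pointwise $\ell$-th power, and so is inverse to $\br$. It remains to prove that
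\begin{equation}\label{eq_twisted}
\ev\circ(\gamma,1)\circ P\circ(\gamma,1)^{-1}=\ev\circ P\qquad\text{on }H(V\boxtimes V^*).
\end{equation}

\emph{Step 4: the remaining arrow.} We may compute with chains of two successive modifications, on which the Satake sheaf is $\cS_V\otimes\cS_{V^*}$; this does not change the direct images on $X^2$. Each modification now has only one leg, so the construction of Step 3 applies over the whole of $\widetilde X^2$. It gives the same map $P$, as one sees where the legs have distinct images in $X$.

At a geometric point $(x,x)\in X^2$, the maps $P$ and $(\gamma,1)P(\gamma,1)^{-1}$ are thus obtained from two lifts of the first leg to $\widetilde X$. The resulting identifications of the restriction to $Y$ with $\cS_V^{\otimes\ell}\otimes\cS_{V^*}^{\otimes\ell}$ differ by a power of $\sigma\otimes1$.

The map $\ev$ factors through restriction to the locus where the second modification is inverse to the first. By localization, only the $\sigma$-fixed part of this locus matters. That part is a disjoint union of copies of the affine Grassmannian $\Gr$ of $G$, on which $\cS_{V^*}$ becomes the Verdier dual $\mathbb{D}\cS_V$ \cite[\S VI.8]{FS}. So it is enough to show that $\sigma\otimes1$ fixes the Tate class of $c^{\otimes\ell}$, for each $c\in H^0(\Gr,\cS_V\otimes\mathbb{D}\cS_V)$.

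The cup product
\[ \bigoplus_iH^i(\Gr,\cS_V)\otimes H^{-i}(\Gr,\mathbb{D}\cS_V)\to H^0(\Gr,\cS_V\otimes\mathbb{D}\cS_V) \]
is dual to the map $\End(\cS_V)\to\bigoplus_i\End H^i(\Gr,\cS_V)$. The latter is injective, because the fibre functor on the Satake category is faithful. So the cup product is surjective, and by additivity we may take $c=c_1\cup c_2$. Then $c^{\otimes\ell}=\pm c_1^{\otimes\ell}\cup c_2^{\otimes\ell}$ is equivariant for the two cyclic permutations separately. (They introduce no signs, since an $\ell$-cycle is even unless $k$ has characteristic $2$.) This proves \eqref{eq_twisted}.
\end{proof}

\begin{corollary}\label{cor_bc}
Let $\tau$ and $E$ be as in Lemma \ref{lem_E}, and suppose that $L\subset E$. Then $\br([a]f)=[a]\br(f)$ for all $a\in A_K\subset A_L$ and all $f\in C_c^\infty(G(L),k)^\sigma$.
\end{corollary}

\begin{proof}
Let $\gamma\in W_K$ lift $\sigma$. A cocycle $c\in Z^1(W_K/Q,\hS)$ is determined by $c(\gamma)$ and $c|_{W_L}$. So we can write
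\[ a(c)=\mu(c(\gamma))\,b(c|_{W_L}) \]
for characters $\mu$ of $\hS$ and $b$ of $Z^1(W_L/Q,\hS)$. Since $a$ is trivial on coboundaries, $b$ takes the coboundary $w\mapsto s/w(s)$ to $\mu(\gamma(s)/s)$.

Let $V$ be induced from a tilting module of $\hG$ having $\mu$ as a weight. Let $e_\mu\in\End V$ be a $\hT$-equivariant projector onto a line of weight $\mu$. The formula
\[ u(c\tau|_{W_L})=b(c)\,\tau(\gamma)^{-1}e_\mu \]
is then equivariant for conjugation by $\hS$. It defines an endomorphism of $\cV$ on the support of $e_L$, which we extend by zero. We find that $z=[a]$.

The function $z'$ is supported on the parameters $c'\tau$, where $c'=(c'_j)$ is a cocycle with values in $\hS^\ell$, the dual of $\Res_{L/K}S$. Its value there is
\[ \prod_j\mu(c'_j(\gamma))\,b(c'_j|_{W_L})=a\Big(\prod_jc'_j\Big). \]
The product map $\hS^\ell\to\hS$ is dual to $S\to\Res_{L/K}S$, so $z'=[a]$. Now apply Proposition \ref{prop_bc}.
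\end{proof}

\section{Multiplicity one}\label{sec_mult}

To begin the descent, we must know that a regular principal series parameter belongs only to the principal series.

\begin{proposition}\label{prop_nosc}
Let $\pi$ be an irreducible supercuspidal representation of $G(K)$. Suppose that $\varphi=\cL(\pi)$ takes values in ${}^LT$, and that the centralizer of $\varphi(I_K)$ in $\hG$ is $\hT$. Then $G=T$.
\end{proposition}

\begin{proof}
Suppose that $G\neq T$. Let $\lambda=2\rho^\vee$, viewed as a character of ${}^LT$ trivial on $\vartheta$. It is trivial on the centre of $\hG$. Let $b=\sum_\alpha\langle\alpha,\lambda\rangle^2>0$, the sum being over all roots. Choose a non-zero idempotent $\varepsilon\in C_c^\infty(G(K),\Qb)$ in the Bernstein block of $\pi$. Choose a prime $\ell\nmid pb\,|\varphi(I_K)|$ at which $\varepsilon$ and $\varphi$ are integral. Let $V$ be a representation of $\lG$ over $k$ which is irreducible of highest weight $\lambda$ for $\hG$, with $\vartheta$ acting trivially on the highest weight line. Set $X=\Div^1_K$.

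\emph{Step 1: Hecke translates.} By Theorem \ref{thm_known}(5), applied to the prime-to-$\ell$ inertia subgroup $I_K^\ell$, the parameter $\varphi$ lies in an open and closed substack $\cX=Z^1(W_K/I_K^\ell,\hT)/\hT$ of $\Par_K$. The character $\lambda$ defines a line bundle $\mathcal{M}$ on $\cX$, which is a $W_K$-stable summand of $\cV$. An element $w\in W_K$ acts on $\mathcal{M}$ by the function $\varphi_1\mapsto\lambda(\varphi_1(w))$. This function takes the same value $\omega(w)$ on all unramified twists of $\pi$. It therefore acts on $\varepsilon$ by the scalar $\omega(w)$, in characteristic $0$ and hence also over $k$.

Let $\cF_0$ be the extension by zero to $\Bun_G$ of the non-zero projective module $C_c^\infty(G(K),k)\varepsilon$, and let $\cF_i=\mathcal{M}^{\otimes i}*\cF_0$. Since $\mathcal{M}$ is invertible on $\cX$, each $R\!\Hom(\cF_i,\cF_i)$ is non-zero and concentrated in degree $0$. An action of $W_K$ on $\cF_i$ is thus determined by the underlying homomorphism to $\operatorname{Aut}(\cF_i)$. Viewing $\omega$ as a local system on $X$, we conclude that
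\begin{equation}\label{eq_summand}
\cF_{i+1}\boxtimes\omega\ \text{ is a direct summand of }\ T_V\cF_i\ \text{ on }\Bun_G\times X.
\end{equation}

\emph{Step 2: a commutator.} A point $x$ of $X$ is a divisor $D_x$ on the Fargues--Fontaine curve. In equal characteristic, $\cO_{D_x}$ is perfect, so the completion of the curve along $D_x$ is canonically an $\cO_{D_x}$-algebra, locally a power series ring. A modification $\cE\dashrightarrow\cE'$ at $x$ therefore has a relative determinant $\det(\ad\cE:\ad\cE')$, which is a line bundle on $D_x$. Its Chern class gives a map
\[ \delta:\cS_V\to\cS_V(1)[2]. \]
Here $k(1)$ is the local system on $X$ formed from the $\ell$-th roots of unity on $D_x$.

Now take two legs $(x,y)\in X^2$, with $k(1)$ always pulled back from the first factor. Let $[\Delta]\in H^2(X^2,k(1))$ be the Chern class of $\cO(D_y)|_{D_x}$. The canonical section of this line bundle refines $[\Delta]$ to a Gysin map $\Delta_*k\to k(1)[2]$, where $\Delta$ is the diagonal. By purity on a disc, this map identifies $k$ with $\Delta^!k(1)[2]$.

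The sheaf $\cS=\cS_{V\boxtimes V}$ is the convolution of the sheaves $\cS_V$ at $x$ and at $y$, in either order. Applying $\delta$ at $x$ gives two maps $\delta_1,\delta_2:\cS\to\cS(1)[2]$, one for each order, and they agree away from the diagonal. Their difference thus factors through $\Delta_*\Delta^!\cS(1)[2]$. Since $\cS$ is universally locally acyclic over $X^2$, we have $\Delta^!\cS(1)[2]=\Delta^*\cS=\cS_{V\otimes V}$. So there is $\kappa\in\End_{\lG}(V\otimes V)$ such that $\delta_1-\delta_2$ is the composite
\begin{equation}\label{eq_comm}
\cS\to\Delta_*\cS_{V\otimes V}\xrightarrow{\ \kappa\ }\Delta_*\cS_{V\otimes V}\xrightarrow{\text{Gysin}}\cS(1)[2].
\end{equation}

Let $\kappa_0$ be the eigenvalue of $\kappa$ on the line of weight $2\lambda$. Pull back \eqref{eq_comm} along the section of the Hecke stack induced through $\lambda$ by the modification $\cO\dashrightarrow\cO(D_x+D_y)$ of line bundles. This section lies in the open Schubert cell of each fibre. There $\cS$ has rank one, $\kappa$ acts by $\kappa_0$, and both convolution maps are isomorphisms. Modifying first at $y$ twists the root line bundle of $\alpha$ by $\cO(\langle\alpha,\lambda\rangle D_y)$, and the modification at $x$ has length $\langle\alpha,\lambda\rangle$ on this line bundle. So the two determinants differ by the $b$-th power of $\cO(D_y)|_{D_x}$, and
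\[ \kappa_0[\Delta]=\pm b[\Delta]. \]

\emph{Step 3: the contradiction.} Let $\delta_1$ and $\delta_2$ act on $T_{V\boxtimes V}\cF_0$. We take their components on the summand $\cF_2\boxtimes\omega\boxtimes\omega$ given by $\mathcal{M}\otimes\mathcal{M}\subset\cV\otimes\cV$. By the K\"unneth formula, these components lie in $\End(\cF_2)\otimes H^2(X^2,k(1))$. By Step 2, their difference is $\pm b\cdot\mathrm{id}\otimes[\Delta]$.

On the other hand, the component of $\delta$ on the summand \eqref{eq_summand} is an element $d_i\in\End(\cF_{i+1})\otimes H^2(X,k(1))$. If we modify first at $y$, we are evaluating $\delta$ on $\cF_1\boxtimes\omega$, and we get $\pr_1^*d_1$. If we modify first at $x$, we are applying the Hecke operator at $y$ to $d_0$. That operator is linear over sheaves on the first factor $X$, so it affects only the factor $\End(\cF_1)$. Thus both components lie in $\End(\cF_2)\otimes\pr_1^*H^2(X,k(1))$. It follows that $[\Delta]=\pr_1^*\beta_0$ for some $\beta_0\in H^2(X,k(1))$.

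But $X$ is proper and cohomologically smooth \cite[Proposition II.1.21]{FS}, with dualizing complex $k(1)[2]$ by Step 2. The class of the diagonal therefore acts on $H^*(X,k)$ as the identity correspondence. For $\beta\in H^1(X,k)$ we obtain
\[ \beta=\pr_{2*}([\Delta]\cup\pr_1^*\beta)=\pr_{2*}\pr_1^*(\beta_0\cup\beta)=0, \]
as the last class is pulled back from $H^1$ of a point. This is absurd, since the unramified extension of $K$ of degree $\ell$ defines a non-zero class in $H^1(X,k)$.
\end{proof}

\begin{corollary}\label{cor_start}
Let $\tau$ and $E$ be as in Lemma \ref{lem_E}. If $n$ is large enough, then $\Qb[A_E]\to e_E\cH_E(\Qb)$ is an isomorphism.
\end{corollary}

\begin{proof}
We have $S_E=T_E$, and $\tau|_{W_E}$ is the parameter of a character $\theta_0$ of $T(E)$. Take $n$ so large that $\theta_0$ is trivial on $T(E)\cap J_E$.

Let $(M,\pi)$ be the cuspidal support of an irreducible representation on which $e_E=1$, with $M$ standard. Then $\cL(\pi)$ is $\hG$-conjugate to some $c\tau|_{W_E}$. So it normalizes a Borel pair of $\hG$ whose torus is the centralizer of the image of $Q$. This torus contains the centre of $\hM$, and hence lies in $\hM$. After conjugating in $\hM$, we may therefore apply Proposition \ref{prop_nosc} to $M$, whose centre is again a torus. We find that $M=T$. Moreover, $\pi$ is conjugate under the relative Weyl group to $\theta\theta_0$, for a unique character $\theta$ of $A_E$.

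No non-trivial element of $W$ fixes $\tau|_Q$. Parabolic induction, after twisting by $\theta_0$, is therefore an equivalence from $\Qb[A_E]$-modules to the smooth representations on which $e_E=1$; see \cite{Ro}. It is $\Qb[A_E]$-linear by Theorem \ref{thm_known}(2). Under this equivalence, $e_EC_c^\infty(G(E))\epsilon_E$ corresponds to a finite projective module, whose rank at $\theta$ is $\dim\epsilon_EI_{\overline{B}}^G(\theta\theta_0)$.

This space contains a non-zero function supported on $\overline{B}(E)J_E$. Its dimension is at most $1$ by Proposition \ref{prop_rodier}, since a principal series has a unique Whittaker functional up to scalars \cite[\S1]{CS}. So the projective module has rank one, and its endomorphism ring is $\Qb[A_E]$.
\end{proof}

\section{Descent arguments}\label{sec_descent}

\subsection{Regular parameters}

\begin{theorem}\label{thm_regular}
Let $\tau$ be $Q$-regular, and let $n$ be large enough. There is a unique irreducible representation $\pi$ of $G(F)$ with $\cL(\pi)=\tau$ and $\epsilon_F\pi\neq0$. It satisfies $\dim\epsilon_F\pi=1$.
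\end{theorem}

Choose $E$ as in Lemma \ref{lem_E}. For $F\subset K\subset E$, consider the homomorphism
\[ \iota_K(\Lambda):\Lambda[A_K]\to e_K\cH_K(\Lambda),\qquad z\mapsto z\epsilon_K, \]
given by \eqref{eq_ring}. The theorem will follow once we know that $\iota_F(\Qb)$ is an isomorphism. We need two lemmas, in both of which $\ell<p$.

\begin{lemma}\label{lem_down}
Let $L/K$ be a cyclic subextension of $E/F$ of degree $\ell$. If $\iota_L(\cO)$ is an isomorphism, then so is $\iota_K(\cO)$.
\end{lemma}

\begin{proof}
The isomorphism $\iota_L(k)$ is $\sigma$-equivariant. Lemma \ref{lem_brauer}, together with Corollary \ref{cor_bc} for $a=1$, gives bijections
\[ k[A_K]=\widehat{H}^0(k[A_L])\to\widehat{H}^0(e_L\cH_L(k))\xrightarrow{\ \br\ }e_K\cH_K(k). \]
By Corollary \ref{cor_bc}, the composite sends $[a]$ to $[a]\epsilon_K$. These elements therefore form a basis, and $\iota_K(k)$ is an isomorphism.

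Put $R=\cO[A_K]$ and $\cH=e_K\cH_K(\cO)$. Both are torsion-free and $\varpi$-adically separated. So $R\to\cH$ is injective, and $\varpi$ acts bijectively on the cokernel. The cokernel is a finite $R$-module by Theorem \ref{thm_known}(4), so it is killed by some $r\in1+\varpi R$. By separatedness $r$ is not a zero-divisor in $\cH$, and thus $\cH\subset R[1/r]$. Since $R[1/\ell]$ is normal and $\cH$ is finite over $R$, we get $\cH[1/\ell]=R[1/\ell]$. Hence the cokernel is zero.
\end{proof}

\begin{lemma}\label{lem_integral}
Suppose that $\ell\nmid[E:K]$ and $\mu_\ell\subset K$. If $\iota_K(\Qb)$ is an isomorphism, then so is $\iota_K(\cO)$.
\end{lemma}

\begin{proof}
An element of $e_K\cH_K(\cO)$ can be written uniquely as $z\epsilon_K$, with $z\in\cO[A_K][1/\ell]$. We must show that $z$ is integral.

Let $S_0$ be the maximal split quotient of $S$, and $S_1$ the anisotropic kernel of $S\to S_0$. By the construction of $E$, the group $W_K$ acts on $X_*(S_1)$ through a quotient of order prime to $\ell$. It has no invariants, and so none modulo $\ell$. Since $\mu_\ell\subset K$, the compact group $S_1(K)$ has no $\ell$-torsion. Let $A_0$ be the quotient of $S_0(K)$ by its largest compact subgroup of pro-order prime to $\ell$. Then the kernel of $A_K\to A_0$ is finite, of order prime to $\ell$. By Fourier inversion on this kernel, it is enough to prove the following: for each character $\theta$ of $A_K$ of finite order, the image $z_\theta$ of $z$ under
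\[ \Qb_\ell[A_K]\to\Qb_\ell[A_0],\qquad[a]\mapsto\theta(a)[a], \]
is integral.

By hypothesis there is an irreducible $\pi$ with $\epsilon_K\pi\neq0$ whose parameter is the twist of $\tau|_{W_K}$ by $\theta$. Let $(M,\pi_M)$ be its cuspidal support. The connected centralizer of the parameter is $\hS_0=(\hS^{W_K})^\circ$. An element conjugating $\cL(\pi_M)$ to this parameter therefore carries the torus $(Z(\hM)^{W_K})^\circ$ into $\hS_0$.

These two tori have the same dimension. Indeed, the Bernstein block of $\pi$ defines a non-zero idempotent of $e_K\cH_K(\Qb)=\Qb[A_K]$. So the parameters of the unramified twists of $\pi_M$ fill a connected component of the spectrum of this ring, and that component has dimension $\dim S_0$. We may thus identify $S_0$ with the maximal split torus quotient of $M$, compatibly with twisting parameters.

The central character of $\pi_M$ has finite order, so $\pi_M$ has an invariant admissible $\cO$-lattice $\pi_M^\circ$ \cite[II.4.12]{Vi}. Let $P$ be a parabolic subgroup with Levi factor $M$, and consider
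\[ \epsilon_K\,I_P^G(\pi_M^\circ\otimes\cO[A_0]), \]
where $M(K)$ acts on $\cO[A_0]$ through $S_0(K)$. Pro-$p$ groups map trivially to $A_0$, so this module is isomorphic to $\epsilon_KI_P^G(\pi_M^\circ)\otimes\cO[A_0]$. It is thus finite, free and non-zero over $\cO[A_0]$. The element $z\epsilon_K$ acts on it by the scalar $z_\theta$, as Theorem \ref{thm_known}(2) shows at each character of $A_0$. Hence $z_\theta\in\cO[A_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_regular}]
The extension $E/F$ is tame, so its Galois group is metacyclic, and in particular supersoluble. For each integer $i\geq1$ it therefore has a normal Hall subgroup for the set of primes greater than $i$. Let $E_i$ be the fixed field of this subgroup, so that
\[ F=E_1\subset E_2\subset\dots\subset E_{p-1}=E. \]
We show by decreasing induction that $\iota_{E_i}(\Qb)$ is an isomorphism. For $i=p-1$ this is Corollary \ref{cor_start}.

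If $E_{i-1}\neq E_i$, then $i=\ell$ is prime, and $\Gal(E_\ell/E_{\ell-1})$ is an $\ell$-group. All prime factors of $[E:E_\ell]$ exceed $\ell$, while $[E_\ell(\mu_\ell):E_\ell]$ divides $\ell-1$. Since $\mu_\ell\subset E$, we get $\mu_\ell\subset E_\ell$. By Lemma \ref{lem_integral}, $\iota_{E_\ell}(\cO)$ is an isomorphism. By repeated use of Lemma \ref{lem_down}, so is $\iota_{E_{\ell-1}}(\cO)$. By Theorem \ref{thm_known}(3), so is $\iota_{E_{\ell-1}}(\Qb)$.
\end{proof}

\subsection{Irreducible parameters}

In this subsection we assume that the centre of $G$ is anisotropic, and that $\tau:W_F\to\lG$ has finite image and finite centralizer. We will use the fact that a representation whose parameter has finite centralizer is supercuspidal, by compatibility with parabolic induction. The next lemma is due to Kaletha \cite[Lemma 4.1.3]{Ka}.

\begin{lemma}
The centralizer $\hM$ of $\tau(P_F)$ is connected. The connected centralizer $C$ of $\tau(I_F)$ is a torus, and the centralizer of $C$ in $\hM$ is a maximal torus of $\hG$.
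\end{lemma}

\begin{proof}
The $p$-group $\tau(P_F)$ normalizes a maximal torus \cite[II.5.16]{SpSt}, and so lies in it. A subgroup of a maximal torus of order prime to $|W|$ has connected centralizer, by induction from \cite[II.4.6]{SpSt}. This proves the first assertion.

An automorphism of finite order of a connected reductive group preserves a Borel pair \cite[Theorem 7.5]{St}, and so fixes the corresponding sum of positive coroots. Frobenius acts on $C$ with finitely many fixed points, so $C$ is a torus. Applying the same fact to a generator of tame inertia acting on $\hM$, we see that $C$ contains a regular cocharacter of $\hM$.
\end{proof}

We conjugate $\tau$ so that this maximal torus is $\hT$. Let $s$ generate $I_F/P_F$, and let $\phi\in W_F$ be a lift of arithmetic Frobenius, so that $\phi s\phi^{-1}=s^q$. The element $\phi$ acts on $C$ through $\tau$. We make the following choices.
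\begin{itemize}
\item $N$ is a common multiple of $|\tau(W_F)|$ and of the order of the finite group $N_{\lG}(C)/Z_{\lG}(C)$.
\item $\mathbb{K}$ is a number field containing $\sqrt q$ over which $\tau$ is defined.
\item $N_0$ is the product of $p!$, $N$, $q^N-1$ and the discriminant of $\mathbb{K}$.
\item $m$ is a large prime with $m\equiv1\pmod N$, and $F'/F$ is the unramified extension of degree $m$, with Frobenius automorphism $\sigma$.
\end{itemize}
Then $\tau(\phi^m)=\tau(\phi)$, and the centre of $G$ remains anisotropic over $F'$. Let
\[ C_m=\{c\in C\mid\phi(c)=c^{q^m}\}, \]
a finite group of order $\det(q^m-\phi\mid X_*(C))$. Let $C'_m$ be its prime-to-$N_0$ part, and $\Sigma$ the set of primes dividing $|C'_m|$. Each $c\in C'_m$ defines a tame cocycle $W_{F'}\to C$, with $s\mapsto c$ and $\phi^m\mapsto1$. Let $\tau_c$ be the twist of $\tau|_{W_{F'}}$ by this cocycle, and let $\Phi$ be the set of conjugacy classes of the $\tau_c$. Since the order of $c$ is prime to $|\tau(I_F)|$, we have $\tau_c(I_F)=\langle c\rangle\times\tau(I_F)$.

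\begin{lemma}\label{lem_twists}
The following hold when $m$ is large enough.
\begin{enumerate}
\item Each $\tau_c$ has finite centralizer, and some $\tau_c$ is $Q$-regular.
\item We have ${}^\sigma\tau_c=\tau_{c^j}$, where $j=q^{m-1}$. The only element of $\Phi$ fixed by $\sigma$ is $\tau_1$.
\item For $\ell\in\Sigma$, the set $\Phi$ is the set of $\Qb_\ell$-points of an open and closed substack of $\Par_{F'}$ over $\cO$. For $\ell=m$, the same is true of $\{\tau_1\}$.
\item The prime $m$ divides neither the order of the centralizer of $\tau$, nor the pro-order of any compact subgroup of $G(F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The connected centralizer of $\tau_c$ lies in the finite group $C^\phi$. Let $r=\dim C$, so that $|C_m|\geq(q^m-1)^r$. The group $C_m$ is killed by $q^{mN}-1$, which has the same valuation as $q^N-1$ at each prime less than $m$. So $[C_m:C'_m]$ is bounded independently of $m$.

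A root $\alpha$ of $\hM$ is non-trivial on $C$. Its kernel on $C_m$ lies in $\bigcap_i\ker(\alpha\circ\phi^i)$, a $\phi$-stable subgroup of $C$ of dimension less than $r$. This kernel therefore has $O(q^{m(r-1)})$ elements. For large $m$, we can thus find $c\in C'_m$ on which no root of $\hM$ is trivial. The group $\tau_c(Q)$ normalizes $\hT$ and has order prime to $|W|$. It therefore lies in $\hT$ and has connected centralizer. Since it contains $\tau(P_F)$ and $c$, that centralizer is $\hT$.

(2) The conjugate cocycle sends $s$ to $\phi(c)^{1/q}=c^j$. Suppose that $g$ conjugates $\tau_c$ to $\tau_{c^j}$. By coprimality, $g$ centralizes $\tau(I_F)$ and sends $c$ to $c^j$. So $g$ normalizes $C$, and the automorphism $g^{-1}\phi$ of $C$ sends $c$ to $c^q$. Hence $c^{q^N}=c$, and $c=1$.

(3) Let $c\in C'_m$ have order prime to $\ell$. Apply Theorem \ref{thm_known}(5) to $\tau_c$ and the prime-to-$\ell$ inertia subgroup $I_F^\ell$. Here $H^\circ=C$. Since $H/H^\circ$ is finite \'etale, the twists of $\tau_c$ by cocycles $W_{F'}/I_F^\ell\to C$ form an open and closed substack. As $1-\phi$ is surjective on $C$, any such cocycle over $\Qb_\ell$ is cohomologous to one that is trivial on $\phi^m$. It is then given by an element of $C_m$ of $\ell$-power order. This proves the first assertion. The second follows too, since $|C_m|\equiv\det(q-\phi)\not\equiv0\pmod m$ for large $m$.

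(4) The first assertion is clear. For the second, embed $G$ in some $\GL_d$, and note that $|\GL_d(\mathbb{F}_{q^m})|\equiv|\GL_d(\Fq)|\pmod m$.
\end{proof}

Fix such an $m$, and fix $c$ with $\tau_c$ $Q$-regular. Take $n$ large enough for Theorem \ref{thm_regular} to apply to $\tau_c$ over $F'$, with the additive character $\psi_{F'}$. Let $\pi_c$ be the resulting supercuspidal representation.

\begin{proposition}\label{prop_fixed}
There is a $\sigma$-invariant irreducible representation $\Pi$ of $G(F')$ such that $\cL(\Pi)=\tau_1$ and $\dim\epsilon_{F'}\Pi$ is prime to $m$.
\end{proposition}

\begin{proof}
For a facet $\mathsf{f}$ of the building of $G(F')$, let $U_{\mathsf{f}}$ be the pro-$p$ group of Schneider--Stuhler \cite[\S I.2]{ScSt}, of a fixed large level. These groups are canonical, so they are permuted by $\sigma$. Let $\Gamma_{\mathsf{f}}$ be the finite quotient of the stabilizer of $\mathsf{f}$ by $U_{\mathsf{f}}$, and let $\mathrm{sgn}_{\mathsf{f}}$ be its orientation character. The representation $\pi_c$ is projective, since $G(F')$ has compact centre. The resolution of $\pi_c$ in \cite[Theorem II.3.1]{ScSt} thus gives, for every admissible $\Pi$,
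\begin{equation}\label{eq_EP}
\dim\Hom(\pi_c,\Pi)=\sum_{\mathsf{f}}\frac{(-1)^{\dim\mathsf{f}}}{|\Gamma_{\mathsf{f}}|}\sum_{g\in\Gamma_{\mathsf{f}}}\mathrm{sgn}_{\mathsf{f}}(g)\tr(g^{-1}\mid\pi_c^{U_{\mathsf{f}}})\tr(g\mid\Pi^{U_{\mathsf{f}}}),
\end{equation}
where $\mathsf{f}$ runs over the orbits of facets. Let $\langle\pi_c,\Pi\rangle$ be the same sum, restricted to the elements $g$ of order prime to $\Sigma$. It is integral at $m$, by Lemma \ref{lem_twists}(4).

We claim that $\langle\pi_c,{}^\sigma\Pi\rangle=\langle\pi_c,\Pi\rangle$. Since $\mathbb{K}$ is unramified at $\Sigma$, there is $\alpha\in\Gal(\Qb/\mathbb{K})$ which fixes the roots of unity of order prime to $\Sigma$ and sends $c$ to $c^j$. The representations ${}^\sigma\pi_c$ and ${}^\alpha\pi_c$ both contain the type. By Theorem \ref{thm_known}(3), both have parameter $\tau_{c^j}$. They are therefore isomorphic, by the uniqueness of $\pi_c$. As $\alpha$ fixes the traces of elements of order prime to $\Sigma$, we obtain
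\[ \langle\pi_c,{}^\sigma\Pi\rangle=\langle{}^\alpha\pi_c,{}^\sigma\Pi\rangle=\langle{}^\sigma\pi_c,{}^\sigma\Pi\rangle=\langle\pi_c,\Pi\rangle. \]

Let $\Pi_\Phi$ be the summand of $C_c^\infty(G(F'))\epsilon_{F'}$ with parameters in $\Phi$. It is finitely generated and supercuspidal. It is therefore a finite direct sum, in which each irreducible $\Pi$ with $\cL(\Pi)\in\Phi$ occurs $\dim\epsilon_{F'}\Pi$ times. For $\ell\in\Sigma$, Lemma \ref{lem_twists}(3) shows that $\Pi_\Phi$ comes from a summand of $C_c^\infty(G(F'),\cO)\epsilon_{F'}$. So $\Pi_\Phi^{U_{\mathsf{f}}}$ comes from a projective $\cO[\Gamma_{\mathsf{f}}]$-module, and its character vanishes on elements of order divisible by $\ell$. Applying \eqref{eq_EP} to $\Pi_\Phi$, we find that
\[ 1=\dim\epsilon_{F'}\pi_c=\langle\pi_c,\Pi_\Phi\rangle=\sum_{\cL(\Pi)\in\Phi}\langle\pi_c,\Pi\rangle\dim\epsilon_{F'}\Pi. \]
The non-trivial orbits of $\sigma$ contribute multiples of $m$ to the sum. Hence some $\sigma$-invariant $\Pi$ has $\dim\epsilon_{F'}\Pi$ prime to $m$. Its parameter is $\tau_1$, by Lemma \ref{lem_twists}(2).
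\end{proof}

\begin{proposition}\label{prop_exists}
There is an irreducible generic representation $\pi$ of $G(F)$ with $\cL(\pi)=\tau$.
\end{proposition}

\begin{proof}
Take $\ell=m$. Let $e'\in\cZ_{F'}(\cO)$ be the idempotent cutting out $\tau_1$, and let $e\in\cZ_F(\cO)$ be its pullback under restriction of parameters.

The representation $\Pi$ of Proposition \ref{prop_fixed} is supercuspidal with central character of finite order, so it has an invariant lattice. Its trace thus defines a $\sigma$-invariant linear form on $\cH_{F'}(k)$, and hence a linear form on $\widehat{H}^0(\cH_{F'}(k))$. This form is non-zero on $e'\epsilon_{F'}$. By Lemma \ref{lem_brauer}, we have $\br(e'\epsilon_{F'})\neq0$. Proposition \ref{prop_bc}, with $V$ trivial and $u=e'$, shows that $\br(e'\epsilon_{F'})=e\epsilon_F$.

The idempotent $e\epsilon_F$ is therefore non-zero in characteristic $0$, and acts non-trivially on some irreducible $\pi$. This representation is generic by Proposition \ref{prop_rodier}. After conjugation, $\cL(\pi)$ agrees with $\tau$ on $W_{F'}$. The two parameters then differ by a homomorphism from $\Gal(F'/F)$ to the centralizer of $\tau(W_{F'})=\tau(W_F)$. By Lemma \ref{lem_twists}(4), this homomorphism is trivial.
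\end{proof}

\subsection{Deduction of the main theorem}\label{ssec_main}

It remains to remove the assumption on the centre.

\begin{theorem}\label{thm_main}
Let $G$ be an unramified semisimple group over $F$ whose absolute Weyl group has order prime to $p$. Let $\tau:W_F\to\lG(\mathbb{C})$ be an irreducible parameter. Then $\tau=\cL(\pi)$ for some irreducible generic supercuspidal representation $\pi$ of $G(F)$.
\end{theorem}

\begin{proof}
A power of the image of Frobenius centralizes $\tau$. So $\tau$ has finite image, and we may assume that it is defined over $\Qb$.

The group $G$ descends to $\Fq$, and its centre $Z$ has order prime to $p$. Choose an anisotropic maximal torus $T_1\subset G$ over $\Fq$, for example a twisted Coxeter torus, and let $G_1=(G\times T_1)/Z$. This group has derived group $G$ and centre $T_1$. The kernel of $\hG_1\to\hG$ is a central torus $D$. The obstruction to lifting $\tau$ to a parameter of $G_1$ with finite image lies in
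\[ H^2(F,D(\Qb))\cong H^3(F,X_*(D)), \]
which vanishes because $F$ has strict cohomological dimension $2$. Any lift has finite centralizer, since $T_1$ is anisotropic.

By Proposition \ref{prop_exists}, such a lift is the parameter of an irreducible generic representation of $G_1(F)$. The subgroup $G(F)T_1(F)$ is open of finite index in $G_1(F)$, so the restriction of this representation to $G(F)$ is a finite sum of irreducible representations. One of them, say $\pi$, is generic. Theorem \ref{thm_known}(2), which holds for all reductive groups when $\Lambda=\Qb_\ell$, gives $\cL(\pi)=\tau$. Finally, $\pi$ is supercuspidal because $\tau$ is irreducible.
\end{proof}

\end{document}
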